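\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\GG}{\mathcal G}

\title{On the sectional genus of subvarieties of generic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every subvariety of dimension $k\ge2$, degree $e$ and sectional genus $g$ of a very general hypersurface of large degree $d$ satisfies $2g-2\ge(d-3)e$, with equality exactly for linear sections. There is no restriction on $e$ and no exceptional locus. For fixed $k$ it suffices that $d^{k-1}$ exceed a constant times the codimension, and this order of magnitude is optimal. We also extend Clemens' genus inequality to every dimension, with $k$-planes in the role of lines.
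\end{abstract}

\maketitle

Let $X\subset\PP^n$ be a very general complex hypersurface of degree $d$. Let $Y\subset X$ be an irreducible subvariety of degree $e$, dimension $k\ge1$ and codimension
$$c=n-1-k\ge1 .$$
Write $g$ for the geometric genus of a general linear curve section of $Y$, and put
$$\sigma(Y)=\frac{2g-2}{e}.$$
If $V$ is a desingularization of $Y$ with hyperplane class $H$, then
$$\sigma(Y)=\frac{K_V\cdot H^{k-1}}{H^k}+k-1 .$$
A smooth linear section of $X$ has $\sigma=d-3$. We ask how much smaller $\sigma(Y)$ can be.

For curves, Clemens \cite{C} proved that $\sigma\ge d-2n+1$. Applied to curve sections, this gives
\begin{equation}\label{clemens}
\sigma(Y)\ge d-3-2c .
\end{equation}
Ein \cite{E}, Xu \cite{X} and Voisin \cite{V} developed the method so as to produce sections of twists of $K_V$. Work of Clemens--Ran \cite{ClR}, Pacienza \cite{P} and Coskun--Riedl \cite{CoR} lowers the loss $2c$ to about $3c/2$ away from the lines of $X$, and Abe \cite{A} went further by taking conics into account. The resulting classification of algebraically hyperbolic very general hypersurfaces was recently completed by Lou--Zhao \cite{LZ}. These arguments bound the negativity of the normal bundle of $Y$ in $X$. Even nefness of that bundle would give only $\sigma\ge d-3-c$.

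Less is known when $X$ is not of general type. Chang--Ran \cite{ChR} excluded surfaces with nef anticanonical bundle from the generic quintic threefold. Beheshti--Starr \cite{BS} showed that a hypersurface of index one is not swept out by del Pezzo surfaces. Beheshti--Riedl \cite{BR2} excluded surfaces with $K\cdot H/H^2$ bounded, for $n$ large and $d$ sufficiently close to $n$. Subvarieties whose degree is small compared with $d$ were described by Wu \cite{W} and Chen--Yang \cite{CY}.

Our main result says that in dimension at least two there is no loss at all.

\begin{theorem}\label{main}
Let $k\ge2$ and $c=n-1-k\ge1$. Assume one of the following:
\begin{itemize}
\item[(a)] $d\ge 3c+7$;
\item[(b)] $d-1\ge (k+1)\bigl((2c)^{1/(k-1)}+2\bigr)$;
\item[(c)] $d^{k-1}\ge(1+\epsilon)\,k!\,c$, where $\epsilon>0$ and $c$ is large in terms of $k$ and $\epsilon$.
\end{itemize}
Then every irreducible $k$-dimensional subvariety $Y$ of a very general hypersurface $X\subset\PP^n$ of degree $d$ satisfies
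\begin{equation}\label{sharp}
\sigma(Y)\ge d-3,\qquad\text{that is,}\qquad K_V\cdot H^{k-1}\ge(d-k-2)\,H^k .
\end{equation}
Equality holds if and only if $Y=X\cap\Pi$ for a $(k+1)$-plane $\Pi$.
\end{theorem}

\begin{remark}\label{range}
By (a), the theorem covers all subvarieties of dimension at least two once $d\ge3n-2$. By (b), for fixed $k\ge3$ and large $n$ it covers Calabi--Yau hypersurfaces and reaches far into the Fano range. On the other hand, \eqref{sharp} fails when $d\ge3$ and $c\ge\binom{d+k-2}{k-1}$ (Proposition \ref{fail}). So the codimension allowed in (c) is asymptotically best possible up to the factor $k$.
\end{remark}

The proof uses a second inequality, valid for all $n,d,k$. Binomial coefficients are regarded as polynomials in the upper entry.

\begin{theorem}\label{binomial}
Let $1\le k\le n-2$ and $t\ge-2$. The hypersurfaces of degree $d$ containing a $k$-dimensional subvariety with $\sigma\le t$ lie in a countable union of subvarieties, each of codimension at least
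$$\binom{d+k}{k}-(k+1)c-\binom{t+k+3}{k}.$$
In particular, on a very general hypersurface every such subvariety satisfies
\begin{equation}\label{binom}
\binom{\sigma(Y)+k+3}{k}+(k+1)c\ \ge\ \binom{d+k}{k}.
\end{equation}
\end{theorem}

For $k=1$, \eqref{binom} is exactly \eqref{clemens}. For $t=-2$ the bound is $\binom{d+k}{k}-(k+1)(n-k)$, the expected codimension of the hypersurfaces containing a $k$-plane.

\begin{corollary}\label{cor}
Let $X$ be very general and $1\le k\le n-2$.
\begin{itemize}
\item[(i)] If $\binom{d+k}{k}>(k+1)c+\binom{2k+2}{k}$, then no smooth projective $k$-fold with $-K$ pseudoeffective has a generically finite morphism to $X$.
\item[(ii)] If $Y\subset X$ is a surface not of general type, then
$$11\,(\sigma(Y)+2)\ge(d+1)(d+2)-6(n-2).$$
\end{itemize}
\end{corollary}

For surfaces the hypothesis of (i) reads $(d+1)(d+2)>6n+12$, whereas for $d\ge3$ there are planes on $X$ as soon as $(d+1)(d+2)\le 6n-12$. For surfaces ruled by a rational family of lines, a threshold of this size was found by Beheshti--Riedl \cite{BR1}.

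\begin{remark}
Theorem \ref{main} is false for $k=1$, because of singular plane sections. For curves we obtain nothing beyond \eqref{clemens}. In particular, we do not settle Clemens' conjecture on rational curves on the quintic threefold.
\end{remark}

We start from the same fact as \cite{C} and \cite{ClR}: since $Y$ follows every deformation of $X$, each form of degree $d$ lifts to a section of the normal bundle of $Y$ in $\PP^n$. We reduce modulo $p$, pull these liftings back by Frobenius, and count the sections they generate. One such count gives Theorem \ref{binomial}. A second shows that if $\sigma(Y)\le d-3$, then the normal bundle has a line subbundle $\OO(d)(-\Delta)$ with $\Delta$ small. The liftings survive on the components of $\Delta$, and the first count, applied there in dimension $k-1$, forces $\Delta$ to have degree zero.

Twisting the normal sheaf and appealing to regularity is an idea found in \cite{BS} and \cite{BR2}. The twist of \S2 combines a construction of Eisenbud--Schreyer \cite{ES} with the lim Ulrich sequences of Ma \cite{M} and Iyengar--Ma--Walker \cite{IMW}. The count of \S3 is of the kind used in Hilbert--Kunz theory by Brenner \cite{B} and Trivedi \cite{T}.

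The deformation theory is confined to \S1. Theorem \ref{binomial} and Corollary \ref{cor} are proved in \S2. The subbundle is constructed in \S3 and the divisor $\Delta$ is studied in \S4. Theorem \ref{main} is deduced in \S5.

\section{Lifting data}

Fix $n$ and $d$, and set $\delta=d-1$. Let $S_d$ be the space of forms of degree $d$ on $\PP^n$. For $0\neq F\in S_d$, let $X_F$ be the hypersurface it defines.

A \emph{lifting datum} of dimension $k\ge1$ and rank $c+1\ge1$ consists of:
\begin{itemize}
\item a smooth irreducible projective $k$-fold $V$;
\item a morphism $f:V\to\PP^n$, generically finite onto its image;
\item a globally generated vector bundle $E$ of rank $c+1$ on $V$;
\item a homomorphism $\varphi:E\to\OO(\delta)$.
\end{itemize}
Twists refer to $H=f^*\OO(1)$. In this definition $c$ is not tied to $n$. The \emph{defect} of the datum is the codimension in $S_d$ of
$$W=\{G\in S_d:\ f^*G\in\varphi\bigl(H^0(V,E(1))\bigr)\}.$$
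We put
$$e=H^k,\qquad \deg M=\frac{c_1(M)\cdot H^{k-1}}{e},\qquad D=\det E,\qquad b=\deg E\ge0 .$$
Slopes on $V$ are computed with this normalized degree.

\begin{lemma}\label{def}
The pairs $(F,Y)$, with $Y\subset X_F$ irreducible of dimension $k$, are parametrized by countably many irreducible varieties $B$ with the following property. Let $\nu$ be the codimension of the image of $B$ in $S_d$. Then for each $(F,Y)\in B$ some desingularization $f:V\to Y$ carries a lifting datum of rank $n-k$ and defect at most $\nu$. Its bundle $E$ is generically the quotient of $\OO^{n+1}$ by the affine tangent spaces of $Y$. Moreover
\begin{equation}\label{can}
K_V+(k+1)H-D\ \text{ is effective},\qquad\text{so that}\qquad b\le\sigma(Y)+2 .
\end{equation}
\end{lemma}

\begin{proof}
The pairs are the points of open subsets of countably many relative Hilbert schemes. By resolution of singularities, generic smoothness and noetherian induction, we may stratify these by smooth irreducible varieties $B$ with two properties. First, $B\to S_d$ has constant rank. Second, the family over $B$ has a simultaneous desingularization $\mathcal V\to B$.

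Let $V$ be the fibre over $(F,Y)$, and let $N$ be the cokernel of $T_V\to f^*T_{\PP^n}$. Take a tangent vector to $B$ at $(F,Y)$, with image $G\in S_d$. Its local lifts to $T_{\mathcal V}|_V$ differ by sections of $T_V$, so they define a section $v$ of $N$. Differentiating the identity $F\circ f=0$ gives
$$dF(v)=-f^*G .$$
The forms $G$ obtained in this way fill a subspace of codimension $\nu$.

Now blow up $V$ so that the Gauss map becomes a morphism, and let $E$ be the pullback of the universal quotient bundle. The map $\OO(1)^{n+1}\to E(1)$ factors through the pullback of $N$. The map $(\partial F/\partial x_i):\OO^{n+1}\to\OO(\delta)$ factors through a map $\varphi:E\to\OO(\delta)$. Both assertions hold generically, hence everywhere, since the targets are torsion free. This gives the datum.

Finally, $T_V\to\ker(f^*T_{\PP^n}\to E(1))$ is generically an isomorphism. Its determinant gives \eqref{can}.
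\end{proof}

A very general $F$ avoids the images of all the non-dominant $B$. Thus \emph{every} $Y$ in a very general hypersurface carries a datum of defect zero.

We shall \emph{reduce modulo $p$} in the usual sense. Finitely many varieties, sheaves and maps are spread out over a finitely generated subring of $\CC$. After localizing, we pass to the geometric fibre over a closed point, whose field we call $\kappa$. This can be done so as to preserve smoothness, irreducibility, dimensions, linear independence, global generation, ampleness and intersection numbers. Only numerical conclusions will be carried back to $\CC$.

We write $q$ for a power of $p$, and $\GG^{[q]}$ for the corresponding Frobenius pullback of a bundle $\GG$. If a form $G$ lifts to $H^0(E(1))$, then
\begin{equation}\label{frob}
G^q\ \text{ lifts to }\ H^0(E^{[q]}(q)).
\end{equation}

\section{The binomial inequality}

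\begin{proposition}\label{count}
A lifting datum of dimension $k$, rank $c+1$ and defect at most $\nu$ satisfies
\begin{equation}\label{count1}
\binom{d+k}{k}-\nu-(k+1)c\ \le\ \frac1{k!\,e}\prod_{i=1}^k\bigl(D+(i+1)H\bigr)\ \le\ \binom{b+k+1}{k}.
\end{equation}
\end{proposition}

Let $\tau:(\PP^1)^k\to\operatorname{Sym}^k\PP^1\simeq\PP^k$ be the quotient map, so that $\tau^*\OO(1)=\OO(1,\dots,1)$. Let $x_0,\dots,x_k$ be any coordinates on $\PP^k$, and set
$$A_q=\OO(q-1,\,2q-1,\,\dots,\,kq-1).$$

\begin{lemma}\label{ulrich}
We have $h^0(A_q)=k!\,q^k$. If $U$ is the space of forms of degree $d$ in $x_0^q,\dots,x_k^q$, then multiplication
$$U\otimes H^0(A_q)\to H^0(A_q\otimes\tau^*\OO(dq))$$
is bijective.
\end{lemma}

\begin{proof}
The first assertion is the K\"unneth formula. The sections $x_i^q$ define a finite flat map $\tau_q:(\PP^1)^k\to\PP^k$ of degree $k!\,q^k$. For $1\le j\le k$, the bundle $A_q\otimes\tau_q^*\OO(-j)$ has degree $-1$ on the $j$-th factor, so it has no cohomology. Hence $\tau_{q*}A_q$ is $0$-regular, and therefore globally generated. Its rank equals its number of sections, so it is trivial. The second assertion follows.
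\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
Both $D$ and $H$ are nef, so the Khovanskii--Teissier inequalities \cite[\S1.6]{L} give
\begin{equation}\label{kt}
D^j\cdot H^{k-j}\le b^j e\qquad(0\le j\le k).
\end{equation}
This proves the second inequality in \eqref{count1}.

For the first, choose linear forms $x_0,\dots,x_k$ with no common zero on $V$. They define a map $V\to\PP^k$ of degree $e$. Identify $\PP^k$ with $\operatorname{Sym}^k\PP^1$ in a general way, and put
$$Z=V\times_{\PP^k}(\PP^1)^k .$$
This variety is smooth by Kleiman's theorem and connected by the Fulton--Hansen theorem. It has degree $k!$ over $V$ and degree $e$ over $(\PP^1)^k$. We use the same letters for bundles and their pullbacks to $Z$. If $h_1,\dots,h_k$ are the classes of the factors $\PP^1$, then $H=\sum h_i$ on $Z$.

We make three choices.
\begin{itemize}
\item Independent forms $G_1,\dots,G_w\in W$ involving only $x_0,\dots,x_k$, with $w\ge\binom{d+k}{k}-\nu$, together with their lifts.
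\item An integer $a$ and sections $u_1,\dots,u_e\in H^0(Z,aH)$ that are linearly independent over the function field of $(\PP^1)^k$.
\item General sections of $E$, $c$ in number. They are independent outside codimension two, so they give an exact sequence
\begin{equation}\label{det}
0\to\OO^c\to E\to D .
\end{equation}
\end{itemize}

Reduce modulo $p$. Let $z$ run through a basis of $H^0((\PP^1)^k,A_q)$. The $G_i^q$ are independent forms of degree $d$ in $x_0^q,\dots,x_k^q$. By Lemma \ref{ulrich} and the choice of the $u_j$, the products $G_i^q\,u_j\,z$ are linearly independent. By \eqref{frob} they lift to $H^0(Z,E^{[q]}\otimes M_q)$, where
$$M_q=A_q+(q+a)H=qA+(a-1)H,\qquad A=\sum_{i=1}^k(i+1)h_i .$$
Frobenius is flat on $Z$, so \eqref{det} gives
$$w\,e\,k!\,q^k\le c\,h^0(M_q)+h^0(M_q+qD).$$
The classes $A$ and $A+D$ are nef. Letting $q\to\infty$ and using asymptotic Riemann--Roch, we get
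\begin{equation}\label{vol}
w\,e\,(k!)^2\le c\,(A^k)_Z+\bigl((A+D)^k\bigr)_Z .
\end{equation}

It remains to evaluate these numbers. For a set $I$ of $j$ indices, put $h_I=\prod_{i\in I}h_i$. The symmetric group acts on $Z$ over $V$, so $h_I\cdot D^{k-j}$ depends only on $j$. Since $h_i^2=0$, we have $H^j=j!\sum_{|I|=j}h_I$. Hence
$$(h_I\cdot D^{k-j})_Z=(k-j)!\,(H^j\cdot D^{k-j})_V .$$
Expanding, we obtain
$$\bigl((A+D)^k\bigr)_Z=k!\,\Bigl(\prod_{i=1}^k\bigl(D+(i+1)H\bigr)\Bigr)_V,\qquad (A^k)_Z=k!\,(k+1)!\,e .$$
Substituting in \eqref{vol} gives the first inequality of \eqref{count1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{binomial}]
Suppose a family $B$ of Lemma \ref{def} has a member with $\sigma\le t$. That member has $0\le b\le t+2$ by \eqref{can}. Proposition \ref{count} then gives the stated bound on $\nu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) Let $V'\to X$ be such a morphism, with image $Y$. Then $K_{V'}\cdot H^{k-1}\le0$. The Riemann--Hurwitz formula on curve sections gives $\sigma(Y)\le k-1$. This contradicts \eqref{binom}.

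(ii) By \eqref{can}, $D-3H$ is not big. Siu's criterion \cite[Theorem 2.2.15]{L} therefore gives $D^2\le 6\,D\cdot H$. Now \eqref{count1} yields
$$(d+1)(d+2)-6(n-3)\le\frac{D^2+5\,D\cdot H+6H^2}{e}\le 11b+6 ,$$
and $b\le\sigma(Y)+2$.
\end{proof}

\section{Instability}

In this section and the next, we fix a lifting datum of defect zero with $k\ge2$, $c\ge1$ and $\delta\ge1$. Put
$$m=k+1,\qquad\theta(t)=(t+m)^k .$$

Let $V\to V_0\to\PP^n$ be the Stein factorization of $f$. Then $V_0$ is normal, $H$ is ample on it, and $V\to V_0$ is an isomorphism outside a subset of codimension two in $V_0$. So $E$ has a Harder--Narasimhan filtration with respect to $H$. Let $L\subset E$ be its first step, and let $\mu$ be the slope of $L$. After blowing up $V$ and saturating, we may assume that $L$ is a subbundle. The quotient
$$E'=E/L$$
is then a globally generated bundle.

Let $C\subset V$ be the intersection of $k-1$ general members of $|\ell H|$, with $\ell$ large and divisible. It is a smooth irreducible curve. By Flenner's restriction theorem \cite{F}, applied on $V_0$, the Harder--Narasimhan factors of $E$ remain semistable on $C$. Thus the maximal slope of $E|_C$ is $\mu\,(H\cdot C)$.

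Reduce modulo $p$, and choose linear forms $x_0,\dots,x_k$ with no common zero on $V$. The ring $R=\bigoplus_{j\ge0}H^0(V,jH)$ is a finite module over $\kappa[x_0,\dots,x_k]$. Choose $a\ge0$ such that it is generated in degrees at most $a$. For a vector bundle $\GG$ on $V$, set
$$\Gamma_q(\GG)=H^0\bigl(V,\GG^{[q]}(mq+a)\bigr),\qquad h(\GG)=\limsup_{q\to\infty}\frac{k!}{e\,q^k}\dim\Gamma_q(\GG).$$

\begin{lemma}\label{surj}
The map $\Gamma_q(E)\to\Gamma_q(\OO(\delta))=R_{(d+k)q+a}$ is surjective. In particular $h(E)\ge\theta(\delta)$.
\end{lemma}

\begin{proof}
The target is spanned by multiples of monomials $x^\alpha$ in $x_0,\dots,x_k$ of degree at least $(d+k)q$. For such a monomial,
$$\sum_{i=0}^k\Bigl\lfloor\frac{\alpha_i}q\Bigr\rfloor\ge\frac{(d+k)q-(k+1)(q-1)}{q}>d-1 .$$
So $x^\alpha$ is divisible by $G^q$ for some monomial $G$ of degree $d$. Hence the target is the sum of the spaces $G^qR_{kq+a}$, and these lift by \eqref{frob}. The last assertion follows from $d+k=\delta+m$.
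\end{proof}

\begin{lemma}\label{upper}
Let $\GG$ be globally generated, of rank $r$ and degree $y$.
\begin{itemize}
\item[(i)] $h(\GG)\le(r-1)\theta(0)+\theta(y)$.
\item[(ii)] If $\lambda>0$ is rational and the $\mathbb Q$-twist $\GG^*\langle\lambda H\rangle$ is ample on $C$, then
$$h(\GG)\le r\,\theta(0)+y\,\frac{\theta(\lambda)-\theta(0)}{\lambda}.$$
\end{itemize}
\end{lemma}

\begin{proof}
Write the Harder--Narasimhan slopes of $\GG^{[q]}|_C$, repeated according to rank, as $q\mu_j\,(H\cdot C)$ for $j=1,\dots,r$. The $\mu_j$ depend on $q$. They are nonnegative and their sum is $y$. In case (ii) they are at most $\lambda$, since ampleness is preserved by finite pullback and by passing to quotients.

Filter $\Gamma_q(\GG)$ by order of vanishing along $C$. The sheaf $I_C^i/I_C^{i+1}$ is a sum of $\binom{i+k-2}{k-2}$ copies of $\OO_C(-i\ell)$. A semistable bundle of slope $u$ on $C$ has no sections if $u<0$, and at most $u+1$ sections per unit of rank if $u\ge0$. Put $t_j=q(\mu_j+m)+a$. Since $H\cdot C=\ell^{k-1}e$, we find
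\begin{align*}
\dim\Gamma_q(\GG)&\le\sum_{j=1}^r\ \sum_{0\le i\le t_j/\ell}\binom{i+k-2}{k-2}\bigl(\ell^{k-1}e\,(t_j-i\ell)+1\bigr)\\
&=\frac{e\,q^k}{k!}\sum_{j=1}^r\theta(\mu_j)+O(q^{k-1}).
\end{align*}
The error term is uniform because $0\le\mu_j\le y$. Both assertions now follow from the convexity of $\theta$.
\end{proof}

We return to characteristic zero, and set
\begin{equation}\label{xi}
\xi=\frac{c\,m^k}{\delta\,(\delta+m)^{k-2}} .
\end{equation}

\begin{lemma}\label{unstable}
Suppose that $b\le\delta$ and $2\xi<\delta$. Then $L$ is a line bundle, and the numbers
$$x=\delta-\deg L,\qquad y=\deg E'$$
satisfy $0\le y\le x\le\xi$.
\end{lemma}

\begin{proof}
Since $E$ is globally generated, $0\le\mu\le\deg L\le b\le\delta$. Put
$$\vartheta(t)=\frac{\theta(t)-\theta(0)}{t}=\sum_{i=0}^{k-1}(t+m)^i\,m^{k-1-i}.$$

Let $\lambda>\mu$ be rational. All slopes of $E^*\langle\lambda H\rangle$ on $C$ are positive, so it is ample on $C$ by Hartshorne's theorem \cite[\S6.4]{L}. Choose the reduction so that it stays ample. Lemmas \ref{surj} and \ref{upper}(ii) give
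$$\theta(\delta)\le(c+1)\theta(0)+\delta\,\vartheta(\lambda).$$
Letting $\lambda\to\mu$, we obtain $\vartheta(\delta)-\vartheta(\mu)\le c\,m^k/\delta$. On the other hand,
$$\vartheta(\delta)-\vartheta(\mu)\ge(\delta+m)^{k-1}-(\mu+m)^{k-1}\ge(\delta-\mu)(\delta+m)^{k-2}.$$
Hence $\delta-\mu\le\xi$.

It follows that $2\mu>\delta\ge\deg L$, so $L$ has rank one. Therefore $x=\delta-\mu\le\xi$, and $y=b-\mu$ lies between $0$ and $x$.
\end{proof}

\section{The case $b\le d-1$}

We keep the notation of \S3.

\begin{proposition}\label{key}
Suppose that $2\xi<\delta$, and that there is a real number $s>0$ with
\begin{gather}
s^k\ge(c-1)m^k+(\xi+m)^k,\label{s1}\\
\binom{\delta+k}{k-1}>k(c-1)+\binom{s+k}{k-1}.\label{s2}
\end{gather}
If $b\le\delta$, then $b=\delta$ and $E$ has a trivial quotient bundle of rank $c$.
\end{proposition}

Assume these hypotheses, including $b\le\delta$, so that Lemma \ref{unstable} applies. Increasing $s$ slightly, we may take \eqref{s1} to be strict. By \eqref{s2} we have $s<\delta$. Let $D'=\det E'$, a globally generated line bundle of degree $y$. We estimate one intersection number in two ways.

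\begin{lemma}\label{above}
The restriction $\varphi|_L:L\to\OO(\delta)$ is nonzero. Its divisor $\Delta$ has degree $x$, and
$$\Delta\cdot D'\cdot H^{k-2}\le s\,y\,e .$$
\end{lemma}

\begin{proof}
Reduce modulo $p$, and let $Q_q$ be the cokernel of $\Gamma_q(L)\to\Gamma_q(\OO(\delta))$. By Lemma \ref{surj}, $Q_q$ is a quotient of $\Gamma_q(E)/\Gamma_q(L)$, which embeds in $\Gamma_q(E')$. So Lemma \ref{upper}(i) gives
\begin{equation}\label{coker}
\limsup_{q\to\infty}\frac{k!}{e\,q^k}\dim Q_q\le(c-1)m^k+(y+m)^k<s^k .
\end{equation}
If $\varphi|_L$ were zero, the left side would equal $(\delta+m)^k>s^k$. Hence $\varphi|_L\ne0$ and $L=\delta H-\Delta$, with $\Delta$ effective of degree $x$.

Now include $\Delta$ among the data being reduced, and put
$$v_j=\dim H^0(jH)/H^0(jH-q\Delta).$$
A general linear form vanishes identically on no component of $\Delta$. Multiplying by it shows that $v_j\le v_{j+1}$. So for $j=\lfloor sq\rfloor$ we have
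$$v_j\le v_{(d+k)q+a}=\dim Q_q .$$
But $h^0(jH)$ is asymptotic to $e\,s^kq^k/k!$. By \eqref{coker}, $jH-q\Delta$ is therefore effective for large $q$. Intersecting it with the product of nef classes $D'\cdot H^{k-2}$ gives the inequality.
\end{proof}

\begin{lemma}\label{below}
If $x>0$, then $\Delta\cdot D'\cdot H^{k-2}>s\,x\,e$.
\end{lemma}

\begin{proof}
We work over $\CC$. Let $P$ be a component of $\Delta$ with $P\cdot H^{k-1}>0$; there is one because $x>0$. Let $\tilde P$ be a desingularization of $P$. It is generically finite over its image in $\PP^n$.

On $\tilde P$ the map $\varphi$ vanishes on $L$, so it factors through $E'$. The lift to $E(1)$ of any form of degree $d$ thus gives a lift to $E'(1)|_{\tilde P}$. We obtain a lifting datum on $\tilde P$ of dimension $k-1$, rank $c$ and defect zero. Its degree is
$$b_P=\frac{P\cdot D'\cdot H^{k-2}}{P\cdot H^{k-1}} .$$
Proposition \ref{count} says that
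$$\binom{\delta+k}{k-1}\le k(c-1)+\binom{b_P+k}{k-1}.$$
Comparing with \eqref{s2}, we get $b_P>s$.

The components with $P\cdot H^{k-1}=0$ have $P\cdot D'\cdot H^{k-2}\ge0$. Summing over all components, with their multiplicities, proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
If $x>0$, the two lemmas give $x<y$, contrary to Lemma \ref{unstable}. So $x=y=0$ and $b=\delta$.

If the globally generated line bundle $D'$ were nontrivial, it would have a divisor through a general point of $V$. That divisor would have positive degree, since $f$ is generically finite. Hence $D'$ is trivial. A globally generated bundle with trivial determinant is trivial, so $E'$ is trivial.
\end{proof}

\section{Linear sections}

\begin{lemma}\label{num}
The numerical hypotheses of Proposition \ref{key} hold in cases (b) and (c) of Theorem \ref{main}, and in case (a) when $k=2$.
\end{lemma}

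\begin{proof}
(a) Here $m=3$ and $\delta\ge3c+6$, so $\xi=9c/\delta<3$ and $2\xi<\delta$. The number $s=3\sqrt{c+3}$ satisfies \eqref{s1}. Condition \eqref{s2} reads $\delta+2>2c+s$. It holds because $(c+8)^2>9(c+3)$.

(b) The hypothesis implies $\delta^{k-1}\ge m^{k-1}(2c+2^{k-1})$. So $\xi\le c\,m^k/\delta^{k-1}<m/2$, and $2\xi<\delta$. The number $s=m(c-1+2^k)^{1/k}$ satisfies \eqref{s1}, and
$$s^{k-1}\le m^{k-1}(c-1+2^{k-1}).$$
The polynomial $(k-1)!\binom{t+k}{k-1}$ is monic of degree $k-1$ with nonnegative coefficients. Since $m^{k-1}\ge k!$, we conclude that
$$\binom{\delta+k}{k-1}-\binom{s+k}{k-1}\ge\frac{\delta^{k-1}-s^{k-1}}{(k-1)!}\ge k(c+1).$$

(c) As $c\to\infty$, $\xi$ stays bounded and $\delta\to\infty$. Define $s$ by equality in \eqref{s1}. Then $s=O(c^{1/k})$, so $\binom{s+k}{k-1}=o(c)$. Since
$$\binom{\delta+k}{k-1}\ge\frac{d^{k-1}}{(k-1)!}\ge(1+\epsilon)\,k\,c,$$
condition \eqref{s2} holds for large $c$.
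\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first prove the following assertion:
\begin{equation}\label{claim}
\text{if }\sigma(Y)\le d-3,\text{ then }\sigma(Y)=d-3\text{ and $Y$ lies in a $(k+1)$-plane.}
\end{equation}

Suppose we are in one of the cases of Lemma \ref{num}. The datum of Lemma \ref{def} has defect zero, and $b\le\sigma(Y)+2\le\delta$. By Proposition \ref{key}, equality holds throughout and $E$ has a trivial quotient of rank $c$. The composite surjection $\OO^{n+1}\to E\to\OO^c$ is a constant matrix. Its kernel has dimension $k+2$ and contains the affine tangent space at a general point of $Y$. This proves \eqref{claim} in these cases.

There remains case (a) with $k>2$. Cut with a very general linear space $\Lambda$ of codimension $k-2$. As $X$ is very general, $X\cap\Lambda$ is a very general hypersurface of $\Lambda$. The surface $Y\cap\Lambda$ is irreducible and has the same $c$ and $\sigma$ as $Y$. So $\sigma(Y)=d-3$, and $Y\cap\Lambda$ lies in a $3$-plane. Since $Y\cap\Lambda$ spans the intersection of $\Lambda$ with the span of $Y$, we get \eqref{claim} again.

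This proves \eqref{sharp}. In particular $X$ contains no $k$-plane, so $X\cap\Pi$ is a hypersurface of degree $d$ in $\Pi$ for every $(k+1)$-plane $\Pi$. Any component $Y$ of it, of degree $e$, has plane curve sections. Therefore
$$d-3\le\sigma(Y)\le e-3\le d-3 .$$
Thus $X\cap\Pi$ is reduced and irreducible, and it attains equality in \eqref{sharp}. By \eqref{claim} there are no other cases of equality.
\end{proof}

Finally we justify the last part of Remark \ref{range}.

\begin{proposition}\label{fail}
Let $k\ge2$, $d\ge3$ and $c\ge\binom{d+k-2}{k-1}$. Then every hypersurface $X_F\subset\PP^n$ of degree $d$ contains a $k$-dimensional subvariety with $\sigma<d-3$.
\end{proposition}

\begin{proof}
We have
$$\binom{d+k-1}{k-1}\le k\binom{d+k-2}{k-1}\le k(n-k+1).$$
For $d\ge3$, this inequality guarantees that $X_F$ contains a $(k-1)$-plane $\Lambda$ \cite{DM}. The derivatives of $F$ normal to $\Lambda$ define a linear map
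$$\CC^{c+2}\to H^0(\Lambda,\OO(d-1)).$$
The target has dimension at most $c$, so the kernel has dimension at least two. Hence there is a $(k+1)$-plane $\Pi\supset\Lambda$ such that $F|_\Pi$ vanishes doubly along $\Lambda$.

If $F|_\Pi$ is zero or factors, then $X_F\cap\Pi$ contains a hypersurface of $\Pi$ of degree $e<d$, and this has $\sigma\le e-3$. Otherwise $X_F\cap\Pi$ is irreducible, and its general curve section is a singular plane curve of degree $d$. In both cases $\sigma<d-3$.
\end{proof}

\end{document}
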